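# The strong Feller property for Navier–Stokes and Ginzburg–Landau equations forced on finitely many modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Navier–Stokes equation on the torus is strong Feller under the Hairer–Mattingly forcing condition. Four forced directions suffice, at any viscosity. The same holds for Ginzburg–Landau equations in every dimension. The noise may be Brownian, symmetric α-stable for any α∈(0,2), or a more general subordinated Brownian motion. We deduce exponential mixing in total variation and determine when the Donsker–Varadhan large deviation principle holds. For Ginzburg–Landau it holds with no condition on the tails of the noise. For Navier–Stokes it holds if and only if the noise has all polynomial moments.

## 1. Introduction

### 1.1 The equations

Let $S=(S^1,\dots,S^m)$ be a Lévy process with nondecreasing, possibly dependent, coordinates. Assume that for some $c>0$ and $\theta\in(0,1]$,
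$$\mathbb E\,e^{-\lambda S^i_t}\le e^{-ct\lambda^\theta}\qquad(\lambda\ge1,\ t\ge0,\ 1\le i\le m).\tag{1.1}$$
Let $W$ be an independent standard Brownian motion in $\mathbb R^m$. Our noise is the symmetric Lévy process
$$L^i_t=W^i(S^i_t).$$
Examples are Brownian motion, independent symmetric α-stable processes, and rotationally invariant α-stable processes, for all $0<\alpha<2$.

Fix $\nu>0$ and linearly independent real trigonometric polynomials $q_1,\dots,q_m$ on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Put $Qz=\sum z^iq_i$.

**Navier–Stokes.** With $\mathcal K$ the Biot–Savart operator, the vorticity solves
$$du=(\nu\Delta u-\mathcal Ku\cdot\nabla u)\,dt+Q\,dL\tag{NS}$$
in the space $\mathcal X$ of mean-zero functions in $L^2(\mathbb T^2)$. The $q_i$ are nonzero multiples of $\cos k\cdot\xi$ and $\sin k\cdot\xi$, for $k$ in a finite set $\mathcal Z\subset\mathbb Z^2\setminus\{0\}$. As in [HM1], we assume that $\mathcal Z$ generates the group $\mathbb Z^2$ and contains two vectors of different lengths. An example is $\mathcal Z=\{(1,0),(1,1)\}$.

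**Ginzburg–Landau.** For any $d\ge1$, consider
$$du=(\nu\Delta u+f(u))\,dt+Q\,dL\tag{GL}$$
in $\mathcal X=C(\mathbb T^d)$. Here $f$ is a polynomial of odd degree at least three, with negative leading coefficient and $f(0)=0$, such as $u-u^3$. We assume that the span of the $q_i$ contains $1$, $\cos\xi_j$ and $\sin\xi_j$ for $1\le j\le d$.

### 1.2 Results

Write $P_t(x,\cdot)$ for the transition probabilities and $\|\mu-\mu'\|_{TV}=\sup_\Gamma|\mu(\Gamma)-\mu'(\Gamma)|$.

**Theorem 1.** *For (NS) and (GL) and every $t>0$, the map $x\mapsto P_t(x,\cdot)$ is continuous on $\mathcal X$ in total variation. In particular, $P_t$ is strong Feller. The measures $P_t(x,\cdot)$, for $t>0$ and $x\in\mathcal X$, have full support and are mutually equivalent.*

Let $\mathcal L_T=T^{-1}\int_0^T\delta_{u_t}dt$. The *Donsker–Varadhan principle* means the large deviation principle for $\mathcal L_T$ at speed $T$, with the Donsker–Varadhan entropy as good rate function. We take it in the τ-topology, which is generated by all bounded measurable test functions.

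**Theorem 2.** *Equation (GL) has a unique invariant probability measure $\pi$, and*
$$\sup_{x\in\mathcal X}\|P_t(x,\cdot)-\pi\|_{TV}\le Ce^{-ct}.$$
*The Donsker–Varadhan principle holds uniformly over all initial laws.*

**Theorem 3.** *Consider (NS).*

*(a) If $\mathbb E|L_1|^p<\infty$ for some $p>0$, there is a unique invariant probability measure $\pi$, and*
$$\|P_t(x,\cdot)-\pi\|_{TV}\le C(1+\|x\|_{L^2}^p)e^{-ct}.$$

*(b) If $\mathbb E|L_1|^p<\infty$ for all $p>0$, the Donsker–Varadhan principle holds uniformly over bounded sets of initial points.*

*(c) If $\mathbb E|L_1|^p=\infty$ for some $p>0$, then for no initial point does $\mathcal L_T$ satisfy the large deviation upper bound at speed $T$ with a good rate function, even in the weak topology.*

These results rest on a Hörmander theorem in infinite dimensions. Let $H$ be $H^\sigma(\mathbb T^d)$ with $\sigma>d/2$, or its mean-zero subspace. The notation $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and all adjoints refer to $H$. Put
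$$A=\nu(1-\Delta),\qquad \|u\|_\rho=\|e^{\rho|\nabla|}u\|,\qquad e_k=e^{ik\cdot\xi}.$$
Let $\Pi_N$ be the projection onto the space $H_N$ of modes $|k|\le N$. For $q_i\in H$, consider
$$du=(-Au+F(u))\,dt+Q\,dL\tag{1.2}$$
under three assumptions.

**(F)** $F(u)=\sum_{j=1}^rF_j(u,\dots,u)$ with $r\ge2$ and $F_j$ symmetric and $j$-linear. Moreover $F_j(e_{k_1},\dots,e_{k_j})\in\mathbb Ce_{k_1+\dots+k_j}$, and
$$\|A^{-1/2}F_j(u_1,\dots,u_j)\|_\rho\le C\prod_l\|u_l\|_\rho\qquad(0\le\rho\le1).$$

**(G)** For every initial point in $H$ and every càdlàg driving path, the mild solution does not blow up in $H$.

Let $B=r!F_r$. A *tree* is either one of the $q_i$, which has one leaf, or an expression $B(g_1,\dots,g_r)$ with trees $g_l$, whose leaves are those of the $g_l$. Trees are constant Lie brackets of the drift and the noise directions.

**(H)** There is $\gamma\in(1,2)$ such that, for all large $N$, every element of the real orthonormal trigonometric basis of $H_N$ equals $\sum c_gg$, where the $g$ are trees with at most $N^\gamma$ leaves and $\sum|c_g|\le\exp(N^\gamma)$.

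**Theorem 4.** *Assume (1.1), (F), (G) and (H), and let $a=(2-\gamma)/(4+2\gamma)$. For all $t,R>0$ there is $C$ such that*
$$\|P_t(x,\cdot)-P_t(x',\cdot)\|_{TV}\le C\Big(\log\frac1{\|x-x'\|}\Big)^{-a}$$
*whenever $\|x\|,\|x'\|\le R$ and $0<\|x-x'\|\le1/2$.*

We do not claim that this modulus is optimal.

### 1.3 Previous results

Wang, Xiong and Xu [WXX] proved the Donsker–Varadhan principle for the one-dimensional Ginzburg–Landau equation with α-stable noise. They observed that strong dissipation can overcome heavy tails. Their proof uses the strong Feller property, and assumes $\alpha>3/2$ and noise on every mode with prescribed polynomial decay. Gourcy [Go] treated Navier–Stokes with nondegenerate Brownian noise.

The strong Feller property for such equations was known when all modes are forced [FM], or all but finitely many [EH]. For finitely many forced modes, the best results were the following.

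- For Brownian noise, finite-dimensional projections have smooth densities [MP]. Hairer and Mattingly introduced the weaker *asymptotic* strong Feller property, and proved unique ergodicity and exponential mixing in Wasserstein distances [HM1, HM2, HM3].
- Nersesyan, Peng and Xu [NPX] proved the large deviation principle for (NS) with Brownian noise in the weak topology. See [WHZ] for the Boussinesq system.
- For jump noise, Peng, Zhai and Zhang [PZZ] proved uniqueness of the invariant measure of (NS) for infinite-activity subordinators with an exponential moment. This excludes stable noise and gives no mixing rate.

Liu and Xiang proved the strong Feller property for the linear heat equation with rank-one noise whose profile contains every mode [LX1]. They also related the asymptotic strong Feller property to weak observability [LX2].

To our knowledge, Theorem 1, mixing in total variation, and large deviations in the τ-topology are new for these equations even with Brownian noise.

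### 1.4 Method

In both equations, frequency $N$ is reached by brackets of length $O(N)$. We show that a bracket of length $n$ costs only $N^{Cn}$ in the Malliavin matrix. Controlling frequencies up to $N$ therefore costs about $e^{CN\log N}$, while higher frequencies decay like $e^{-ctN^2}$. This gap permits an iteration of Lebeau–Robbiano type [LR], which removes the difference between two nearby solutions in finite time.

Lower bounds for the Malliavin matrix on cones and the regularized control come from [MP, HM1]. The main new point is the dependence on $N$. We obtain it from the Carbery–Wright inequality and a net argument of the kind used for tall random matrices. Conditioning on the clock $S$ follows [Zh, PZZ].

## 2. Preliminaries

Sections 2–5 prove Theorem 4. Write $|w|_t=\sup_{s\le t}|w_s|$ and $\Sigma_t=\sum_iS^i_t$. Stieltjes integrals $\int_s^t$ are over $(s,t]$.

For $t,\varepsilon\in(0,1]$,
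$$\mathbb P(\Sigma_t>\varepsilon)\le \frac{Ct}\varepsilon,\qquad \mathbb P(|L|_t>\varepsilon)\le \frac{Ct}{\varepsilon^2},\qquad \mathbb P(S^i_t\le\varepsilon)\le e^{1-ct\varepsilon^{-\theta}}.\tag{2.1}$$
Indeed, $\mathbb E(1\wedge\Sigma_t)\le C\,\mathbb E(1-e^{-\Sigma_t})\le Ct$. This gives the first bound, and the second follows by Doob's inequality conditionally on $S$. The third follows from (1.1) with $\lambda=1/\varepsilon$.

Fix $S$. For $v:[0,T]\to\mathbb R^m$ put
$$\|v\|_S^2=\sum_i\int_0^T|v^i_s|^2dS^i_s,\qquad (g^v_t)^i=\int_0^tv^i_s\,dS^i_s.$$
Then $|g^v|_T\le\Sigma_T^{1/2}\|v\|_S$. By the Cameron–Martin theorem, the conditional laws of $L$ and $L+g^v$ are equivalent and at total variation distance at most $\|v\|_S$.

For a driving path $w$, let $u_t=\Phi_t(x,w)$ solve
$$u_t=e^{-tA}x+Qw_t+\int_0^te^{-(t-s)A}\big(F(u_s)-AQw_s\big)ds.\tag{2.2}$$
Let $J_{s,t}$ be the propagator of $\dot y=-Ay+DF(u_t)y$. Variation of constants gives
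$$D\Phi_T(x,w)(y,g^v)=J_{0,T}y+\mathcal Av,\qquad \mathcal Av:=\sum_i\int_0^TJ_{s,T}q_i\,v^i_s\,dS^i_s.\tag{2.3}$$
For $M$ so large that all $q_i\in H_M$, define $u^M$ and $J^M$ in $H_M$ by replacing $F$ and $x$ with $\Pi_MF$ and $\Pi_Mx$.

**Lemma 5.** *For every $R\ge2$ there are $T_R\in(0,1]$ and $C_R$ with the following properties. Let $0\le\rho\le1$, $\|x\|_\rho\le R$, $0\le s\le t\le T_R$ and $|w|_t\le R$.*

*(a) We have $\|u_t\|_\rho+\|J_{s,t}q_i\|_\rho\le C_R$, and likewise for $u^M,J^M$.*

*(b) The first two derivatives of $\Phi_t:H\times L^\infty\to H$ at $(x,w)$ are bounded by $C_R$. Here $L^\infty$ carries the supremum norm.*

*(c) We have $\|e^{t|\nabla|}u_t\|\le C_R$, even if $\rho=0$.*

*(d) We have $\|u_t-u^M_t\|+\|J_{s,t}q_i-J^M_{s,t}q_i\|\le C_Re^{-\rho M}$.*

*Proof.* We have $\|A^{1/2}e^{-tA}\|\le Ct^{-1/2}$ in each norm $\|\cdot\|_\rho$. By (F), for small $T_R$ the right side of (2.2) is a contraction on a ball for the norm $\sup_t\|u_t\|_\rho$, uniformly in $\rho$. The same applies to the linearized and Galerkin equations. This proves (a). The contraction is polynomial in $(u,x,w)$, so differentiating the fixed point equation proves (b).

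For (c), which is the usual analytic smoothing [FT], use the norm $\sup_t\|e^{t|\nabla|}u_t\|$ and the bounds $\|A^{j/2}e^{t|\nabla|-tA}\|\le Ct^{-j/2}$ for $j=0,1$ and $t\le1$.

For (d), write
$$u_t-u^M_t=(1-\Pi_M)u_t+\int_0^te^{-(t-s)A}\Pi_M\big(F(u_s)-F(u^M_s)\big)ds.$$
The first term is at most $C_Re^{-\rho M}$ by (a). The second is at most $\frac12\sup_s\|u_s-u_s^M\|$ if $T_R$ is small. The argument for $J$ is the same, with an additional source term of size $C_R\sup_s\|u_s-u^M_s\|$. ∎

By (G) and repeated use of (b), $P_t$ is Feller on $H$.

## 3. A small-ball estimate for long brackets

In this section the clocks $S^i$ are deterministic nondecreasing càdlàg functions on $[0,\tau]$, starting at zero. Thus $L$ is Gaussian.

On a Euclidean space, let $X_0$ be a polynomial vector field, $X_1,\dots,X_m$ constant vector fields, and $f$ a real polynomial. Vector fields also act as derivations. Put $Xw=\sum_{i\ge1}w^iX_i$, and let
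$$x_t=x+\int_0^tX_0(x_s)\,ds+XL_t.$$

**Lemma 6.** *For every integer $b\ge10$ there are $C_b$ and $\Lambda_b$, independent of the dimension, with the following property. Let $\Lambda\ge\Lambda_b$, and let $1\le n\le\Lambda^{1/2}$ be an integer. Assume:*

1. *$|X_0|,|f|\le\Lambda$ on the complex unit ball about $x$, and $|Xw|\le\Lambda|w|$.*
2. *$|X_{a_1}\cdots X_{a_\ell}f(x)|\ge\Lambda^{-n}$ for some $0\le\ell\le n$ and some $a_j\in\{0,\dots,m\}$.*
3. *$\Lambda^{-b}\le\tau\le\Lambda^{-10}$ and $\Sigma_\tau\le\Lambda^{-10}$. Each $S^i$ increases by at least $\Lambda^{-b}$ on every subinterval of length $\tau\Lambda^{-10}$.*

*Then, for every $i$,*
$$\mathbb P\Big(|L|_\tau\le\Lambda^{-10},\ \int_0^\tau f(x_t)^2dS^i_t\le\Lambda^{-C_bn}\Big)\le\frac12.$$

We use two published inequalities. Let $G$ be a polynomial of degree at most $D$ in any number of variables.

- **Markov's inequality [Wi].** On a convex body of minimal width $\omega$, $\sup|\nabla G|\le4D^2\omega^{-1}\sup|G|$.
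- **Carbery–Wright [CW, Theorem 8].** Under a Gaussian measure, $\mathbb P(|G|<\varepsilon\,\mathbb E|G|)\le CD\varepsilon^{1/D}$, with $C$ absolute. This passes to $L^1$ limits of such polynomials.

*Proof.* Set $D=(b+2)(b+8)n$. For large $\Lambda$ we have $D\le\Lambda$ and $4D^2(D+1)\le\Lambda^2$.

**Step 1: polynomial approximation.** For $|w|_\tau\le\Lambda^{-10}$ and complex $z$ with $|z|\le\Lambda^8$, solve
$$x^z_t=x+z\int_0^tX_0(x^z_s)\,ds+zXw_t.$$
The solution stays within $2/\Lambda$ of $x$ and is holomorphic in $z$. Hence $f(x^z_t)=\sum_jz^jf_{j,t}(w)$ with $|f_{j,t}(w)|\le\Lambda^{1-8j}$. Put $G_t=\sum_{j\le D}f_{j,t}$. Then
$$|f(x_t)-G_t(L)|\le\Lambda^{-8D}\quad\text{on }\{|L|_\tau\le\Lambda^{-10}\}.\tag{3.1}$$

Comparing powers of $z$ expresses $f_{j,t}(w)$ through finitely many products and time integrals, with at most $j$ factors of $w$. So $G_t$ is a polynomial of degree at most $D$, defined on all bounded paths. It is continuous under bounded convergence that holds almost everywhere and at time $t$.

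**Step 2: the derivatives of $G_t$.** Let $0=s_0\le s_1\le\dots\le s_k\le s_{k+1}=t\le\tau$, and write $t_l=s_{l+1}-s_l$. Let $\mathbf i=(i_1,\dots,i_k)$.

Consider the path that jumps by $\alpha_l$ in coordinate $i_l$ at time $s_l$. For this path $x^z_t$ is a composition of flows and translations. As a power series,
$$f(x^z_t)=\big(e^{zt_0X_0}e^{z\alpha_1X_{i_1}}e^{zt_1X_0}\cdots e^{z\alpha_kX_{i_k}}e^{zt_kX_0}f\big)(x).$$
Therefore $\partial_{\alpha_1}\cdots\partial_{\alpha_k}G_t$ at $\alpha=0$ equals
$$K_{\mathbf i}=\sum_{k+j_0+\dots+j_k\le D}\ \prod_{l=0}^k\frac{t_l^{j_l}}{j_l!}\ \big(X_0^{j_0}X_{i_1}X_0^{j_1}\cdots X_{i_k}X_0^{j_k}f\big)(x).$$
This is a polynomial of degree at most $D$ on the simplex $\{t_l\ge0,\ \sum t_l\le\tau\}$. Let $\mu_k$ be the maximum of $|K_{\mathbf i}|$ over the simplex and over all $\mathbf i$ of length $k$. Thus $\mu_k=0$ for $k>D$.

Cauchy's estimate on nested balls bounds the value at $x$ of a word of length $\ell\le D$, applied to $f$, by $\Lambda(\ell\Lambda)^\ell\le\Lambda^{2\ell+1}$. Hence
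$$\mu_k\le\Lambda^{2k+1}e^{\tau\Lambda^2}\le\Lambda^{2k+2}.\tag{3.2}$$

The simplex has width at least $\tau/(k+1)$. By Markov's inequality, each derivative in a variable $t_l$ increases the supremum by a factor of at most $\Lambda^2/\tau$. The word in assumption 2 is a derivative at the origin, of order at most $n$, of some $K_{\mathbf i}$ with $\mathbf i$ of length $k_0\le n$. So $\mu_{k_0}\ge\Lambda^{-(b+3)n}$.

We now select a dominant order, in the spirit of [NSW]. Fix $k$ maximizing $\Lambda^{-4k}\mu_k$. The maximum is at least $\Lambda^{-(b+7)n}$. With (3.2), this gives
$$\mu_k\ge\Lambda^{-(b+7)n},\qquad k\le(b+7)n,\qquad \mu_{k+j}\le\Lambda^{4j}\mu_k\quad(j\ge0).\tag{3.3}$$

Let $\mathbf i$ and $(s^*_1,\dots,s^*_{k+1})$ attain $\mu_k$. Put $\eta=\tau\Lambda^{-10}$ and
$$I_l=(c_l,c_l+\eta],\qquad c_l=\big(1-(k+1)\eta/\tau\big)s_l^*+(l-1)\eta\qquad(1\le l\le k+1).$$
These intervals are disjoint, increasing and contained in $(0,\tau]$. Every point of $I_l$ is within $(k+1)\eta$ of $s_l^*$. By Markov's inequality, $K_{\mathbf i}$ differs on their product from its extreme value by at most $2(k+1)^2\Lambda^{-8}\mu_k$. Hence
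$$|K_{\mathbf i}|\ge\mu_k/2\quad\text{for }(s_1,\dots,s_{k+1})\in I_1\times\dots\times I_{k+1}.\tag{3.4}$$

**Step 3: a lower bound in mean square.** Fix $t\in I_{k+1}$. Take a partition of $[0,t]$ that includes the endpoints of $I_1,\dots,I_k$. Replace $L$ by the right-continuous step path that agrees with it at the partition points.

Then $G_t$ becomes a polynomial $G$ in the independent centered Gaussian increments $\zeta_a$. Their variances $\sigma_a^2$ sum to at most $\Lambda^{-10}$. Every partial derivative of $G$ of order $j$ at zero is bounded by $\mu_j$.

For a polynomial $G'$, we have $\mathbb EG'(\zeta)=\big(\exp(\frac12\sum_a\sigma_a^2\partial_a^2)G'\big)(0)$. So for $\mathbf a=(a_1,\dots,a_k)$, (3.3) gives
$$|\mathbb E\,\partial_{\mathbf a}G(\zeta)-\partial_{\mathbf a}G(0)|\le\sum_{j\ge1}\frac{\Lambda^{-10j}}{2^jj!}\mu_{k+2j}\le\frac{\mu_k}4.$$

Consider the tuples in which $a_l$ labels an increment of coordinate $i_l$ within $I_l$. For these, (3.4) gives $|\mathbb E\,\partial_{\mathbf a}G|\ge\mu_k/4$. Omitting increments of zero variance, the products $\prod_l\zeta_{a_l}/\sigma_{a_l}$ are orthonormal. By Gaussian integration by parts, their inner products with $G$ are $(\prod_l\sigma_{a_l})\,\mathbb E\,\partial_{\mathbf a}G$. Bessel's inequality and assumption 3 yield
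$$\mathbb EG^2\ge(\mu_k/4)^2\Lambda^{-bk}.$$

As the mesh tends to zero, $G(\zeta)\to G_t(L)$ in every $L^p$ with $p<\infty$, by dominated convergence. Put $Y=\int_0^\tau G_t(L)^2dS^i_t$. Integrating over $t\in I_{k+1}$ and using (3.3), we obtain
$$\mathbb EY\ge(\mu_k/4)^2\Lambda^{-b(k+1)}\ge\Lambda^{-(b+2)(b+8)n}=\Lambda^{-D}.$$

**Step 4: conclusion.** The variable $Y$ lies in the $L^2$-closure of the Gaussian polynomials of degree at most $2D$. Carbery–Wright gives
$$\mathbb P(Y<\Lambda^{-3D})\le CD/\Lambda\le1/2.$$
If $Y\ge\Lambda^{-3D}$ and $|L|_\tau\le\Lambda^{-10}$, then (3.1) gives
$$\Big(\int_0^\tau f(x_t)^2dS^i_t\Big)^{1/2}\ge\Lambda^{-3D/2}-\Lambda^{-8D}>\Lambda^{-2D}.$$
The lemma follows with $C_b=4(b+2)(b+8)$. ∎

## 4. Observability of the linearized equation

The clock is now random again. Put $\kappa=(2-\gamma)/4$, so that $\gamma=2-4\kappa$. For a large real number $N$, define
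$$T=\rho=N^{-\kappa},\quad \delta=\exp(-N^{2-2\kappa}),\quad M=N^2,\quad \Lambda=\lceil N^{2d+3}\rceil,\quad h=\Lambda^{-22}.\tag{4.1}$$
Constants and lower thresholds for $N$ may depend on $R$, but not on $x$.

**Proposition 7.** *Let $\|x\|_\rho\le R$ and let $N$ be large. With probability at least $1-1/N$, every $\varphi\in H$ with $\|\Pi_N\varphi\|\ge\frac12\|\varphi\|$ satisfies*
$$\sum_i\int_0^h\langle J_{t,h}q_i,\varphi\rangle^2dS^i_t\ge\exp(-N^{2-3\kappa})\|\varphi\|^2.\tag{4.2}$$

*Proof.* **Step 1: the Galerkin adjoint.** On $H_M$, let $Y_0(u)=-Au+\Pi_MF(u)$ and $Y_i=q_i$. For $\psi\in H_M$, solve the adjoint equation *forward* in time:
$$\dot p_t=-DY_0(u^M_t)^*p_t,\qquad p_0=\psi.$$
Write $p_t=U_t\psi$. The pair $(u^M,p)$ is adapted. It solves an equation of the form in Section 3, with
$$X_0(u,p)=\big(Y_0(u),-DY_0(u)^*p\big),\qquad X_i=(q_i,0).$$
We have $\dim H_M\le\Lambda$. On any complex ball of fixed radius about the origin, $X_0$ and $DY_0$ are bounded by $CM^2\le\Lambda$.

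**Step 2: brackets.** For a vector field $Y$ on $H_M$, put $f_Y(u,p)=\langle p,Y(u)\rangle$. With $\mathrm{ad}_ZY=DY\,Z-DZ\,Y$, direct differentiation gives
$$X_af_Y=f_{\mathrm{ad}_{Y_a}Y}\qquad(0\le a\le m).$$

Let $n=\lceil2N^\gamma\rceil$, so $n\le\Lambda^{1/2}$. A tree with at most $N^\gamma$ leaves has at most $n$ nodes. It and all its subtrees have frequencies at most $CN^\gamma\le M$, so the projection $\Pi_M$ does not affect them. Thus
$$B(g_1,\dots,g_r)=\mathrm{ad}_{g_1}\cdots\mathrm{ad}_{g_r}Y_0=-\mathrm{ad}_{g_1}\cdots\mathrm{ad}_{g_{r-1}}\mathrm{ad}_{Y_0}g_r.$$
By the first equality, a tree $g$ with $\ell$ nodes is a Lie monomial of length $\ell$ in the $Y_a$. By the Jacobi identity, $\mathrm{ad}_g$ is then a signed sum of $2^{\ell-1}$ products of $\ell$ operators $\mathrm{ad}_{Y_a}$. By the second equality and induction, $g$ is a signed sum of at most $2^\ell$ fields $\mathrm{ad}_{Y_{a_1}}\cdots\mathrm{ad}_{Y_{a_{\ell-1}}}q_i$.

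Suppose $\|\Pi_Np\|\ge1/4$. Some basis element $e$ of $H_N$ has $|\langle p,e\rangle|\ge\Lambda^{-1/2}/4$. By (H), for every $u$ there are an index $i$ and a word of length $\ell\le n$ such that
$$|X_{a_1}\cdots X_{a_\ell}f_{q_i}(u,p)|\ge\tfrac14\Lambda^{-1/2}2^{-n}\exp(-n)\ge\Lambda^{-n}.\tag{4.3}$$

**Step 3: one covector.** Fix an integer $b\ge36/\theta$. Call the clock *regular* if $\Sigma_h\le\Lambda^{-10}$ and each $S^i$ increases by at least $\Lambda^{-b}$ on every subinterval of $[0,h]$ of length $\Lambda^{-35}$. Apply (2.1) on a grid of mesh $\Lambda^{-35}/2$. This shows that the clock is regular outside an event of probability $O(\Lambda^{-12})$. Also by (2.1), the event
$$\Omega_0=\{|L|_h\le\tfrac12\Lambda^{-10}\}$$
has probability $1-O(\Lambda^{-2})$.

Condition on a regular clock. As long as $|L|_t\le\frac12\Lambda^{-10}$, Lemma 5 gives $\|u^M_t\|\le C_R$, and so $\|U_t-I\|\le2\Lambda h\le1/100$. Define
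$$\mathcal C=\{\psi\in H_M:\|\psi\|=1,\ \|\Pi_N\psi\|\ge\tfrac13\},\qquad O(\psi)^2=\sum_i\int_0^h\langle U_t\psi,q_i\rangle^2dS^i_t.$$

Fix $\psi\in\mathcal C$, and divide $[0,h]$ into $\Lambda^3$ intervals of length $\tau=\Lambda^{-25}$. Suppose the bound defining $\Omega_0$ holds up to the start of one of them. At that time $\|p\|\le2$ and $\|\Pi_Np\|\ge1/4$.

Given $S$, the process $L$ has independent increments. By (4.3), Lemma 6 therefore applies on this interval conditionally on the past, with $f=f_{q_i}$ for some $i$ determined by the past. On $\Omega_0$, all increments of $L$ are at most $\Lambda^{-10}$. With $\varepsilon=\Lambda^{-C_bn/2}$, successive conditioning gives
$$\mathbb P\big(\Omega_0,\ O(\psi)\le\varepsilon\mid S\big)\le2^{-\Lambda^3}.\tag{4.4}$$

**Step 4: all covectors.** On $\Omega_0$, $O$ is a seminorm with $O(\psi)\le\|\psi\|$. The set $\mathcal C$ contains an $\varepsilon/2$-net of cardinality at most
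$$(5/\varepsilon)^\Lambda\le\exp(C\Lambda^{3/2}\log\Lambda).$$
Take a union bound in (4.4). Outside an event of total probability at most $1/N$, the clock is regular, $\Omega_0$ holds, and $O\ge\varepsilon/2$ on all of $\mathcal C$.

On this event let $\|\varphi\|=1$ and $\|\Pi_N\varphi\|\ge1/2$. Put $\psi=U_h^{-1}\Pi_M\varphi$. Then $\|\psi-\Pi_M\varphi\|\le1/99$, so $\psi/\|\psi\|\in\mathcal C$ and $O(\psi)\ge\varepsilon/5$. By duality,
$$\langle U_t\psi,q_i\rangle=\langle\varphi,J^M_{t,h}q_i\rangle.$$
By Lemma 5(d), replacing $J^M$ with $J$ changes this quantity by at most $C\exp(-N^{2-\kappa})$. Since $\log(1/\varepsilon)\le CN^{2-4\kappa}\log N$, inequality (4.2) follows. ∎

We now combine this estimate with dissipation. Let $\mathcal A$ be the operator in (2.3) on $[0,T]$.

**Proposition 8.** *Let $\|x\|_\rho\le R$ and let $N$ be large. With probability at least $1-CT$, we have $|L|_T\le1$, $\Sigma_T\le1$, and*
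$$\|J_{0,T}^*\varphi\|^2\le\delta^{-1/4}\|\mathcal A^*\varphi\|_S^2+\delta^2\|\varphi\|^2\quad\text{for all }\varphi\in H.\tag{4.5}$$
*On this event, every $y\in H$ has a control $v$, depending measurably on $(S,L)$, with*
$$\|v\|_S\le\delta^{-1/8}\|y\|,\qquad\|J_{0,T}y+\mathcal Av\|\le\delta\|y\|.\tag{4.6}$$

*Proof.* Call $t\in[h,T]$ *good* if the conclusion of Proposition 7 holds for the window $(t-h,t]$. On $\{|L|_{t-h}\le1\}$ we have $\|u_{t-h}\|_\rho\le C_R$. Since $(S,L)$ is a Lévy process, Proposition 7 with radius $C_R$ gives
$$\mathbb P(t\text{ is not good},\ |L|_T\le1)\le1/N.$$
Use Fubini's theorem, Chebyshev's inequality and (2.1). Outside an event of probability $CT+4/N\le C'T$, we have $|L|_T\le1$ and $\Sigma_T\le1$, and the good times have measure at least $T/2$.

Work on this event, and put $p_t=J_{t,T}^*\varphi$. By (F),
$$|\langle DF(u_t)p,p\rangle|\le C\|p\|\,\|A^{1/2}p\|.$$
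The adjoint equation therefore gives
$$-\frac d{dt}\|p_t\|^2\le-\|A^{1/2}p_t\|^2+C\|p_t\|^2.\tag{4.7}$$

Suppose first that $\|\Pi_Np_t\|\ge\frac12\|p_t\|$ at some good time $t$. Since $\langle J_{s,t}q_i,p_t\rangle=\langle J_{s,T}q_i,\varphi\rangle$, inequalities (4.7) and (4.2) give
$$\|p_0\|^2\le C\|p_t\|^2\le C\exp(N^{2-3\kappa})\|\mathcal A^*\varphi\|_S^2\le\delta^{-1/4}\|\mathcal A^*\varphi\|^2_S.$$
Otherwise $\|A^{1/2}p_t\|^2\ge\frac34\nu N^2\|p_t\|^2$ at every good time. Then (4.7) gives
$$\|p_0\|^2\le C\exp(-\tfrac38\nu N^{2-\kappa})\|\varphi\|^2\le\delta^2\|\varphi\|^2.$$
This proves (4.5).

For (4.6), set
$$\beta=\delta^{9/8},\qquad\varphi=(\mathcal A\mathcal A^*+\beta^2)^{-1}J_{0,T}y,\qquad v=-\mathcal A^*\varphi.$$
Let $Z^2=\|\mathcal A^*\varphi\|_S^2+\beta^2\|\varphi\|^2$. By (4.5),
$$Z^2=\langle y,J_{0,T}^*\varphi\rangle\le\delta^{-1/8}\|y\|Z.$$
Thus $\|v\|_S\le Z\le\delta^{-1/8}\|y\|$. Also $J_{0,T}y+\mathcal Av=\beta^2\varphi$ has norm at most $\beta Z\le\delta\|y\|$. ∎

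## 5. Proof of Theorem 4

Regard $\delta$ as the free parameter in (4.1). Then $T=\rho=(\log1/\delta)^{-a}$. For a continuous function $\chi:H\to[0,1]$, put
$$\operatorname{osc}_\delta\chi(x)=\sup_{\|y\|\le\delta}|\chi(x+y)-\chi(x)|.$$
This function is lower semicontinuous, hence measurable.

**Lemma 9.** *If $\delta$ is small and $\|x\|_\rho\le R$, then for every such $\chi$,*
$$\operatorname{osc}_\delta(P_T\chi)(x)\le P_T(\operatorname{osc}_{\delta^{5/4}}\chi)(x)+CT.$$

*Proof.* The control in Proposition 8 is not adapted. We compute it from one part of the noise and use it to shift a small independent part.

Let $L^{(0)}$ and $L^{(1)}$ be built from the same clock $S$ and independent Brownian motions. With $\eta=\delta^{1/2}$, realize the noise as
$$L=\sqrt{1-\eta^2}\,L^{(0)}+\eta L^{(1)}.$$
Fix $y$ with $\|y\|\le\delta$. Let $v$ be the control (4.6) for the trajectory driven by $L^{(0)}$. Set $v=0$ outside the event of Proposition 8. Then $\|v\|_S\le\delta^{7/8}$.

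Conditionally on $(S,L^{(0)})$, adding $g^v$ to $L$ amounts to shifting $L^{(1)}$ by the deterministic path $g^v/\eta$. Hence
$$\|\mathrm{Law}(L+g^v)-\mathrm{Law}(L)\|_{TV}\le\delta^{3/8}.\tag{5.1}$$

With probability at least $1-CT$, the event of Proposition 8 holds for $L^{(0)}$, and $|L^{(1)}|_T\le1$. Then $|L-L^{(0)}|_T\le2\eta$ and $|g^v|_T\le\delta^{7/8}$. By Lemma 5(b),
$$\begin{aligned}\Phi_T(x+y,L+g^v)-\Phi_T(x,L)&=\int_0^1D\Phi_T(x+\lambda y,L+\lambda g^v)(y,g^v)\,d\lambda\\&=D\Phi_T(x,L^{(0)})(y,g^v)+O(\eta\,\delta^{7/8}).\end{aligned}$$
By (2.3) and (4.6), this has norm at most $\delta^2+C\delta^{11/8}\le\delta^{5/4}$. Together with (5.1), we obtain
$$|P_T\chi(x+y)-P_T\chi(x)|\le\mathbb E\operatorname{osc}_{\delta^{5/4}}\chi(\Phi_T(x,L))+CT+\delta^{3/8}.$$
Since $\delta^{3/8}\le T$, taking the supremum over $y$ proves the lemma. ∎

**Iteration.** Put
$$\delta_j=\delta^{(5/4)^j},\qquad T_j=(5/4)^{-aj}T,\qquad t_j=\sum_{l<j}T_l,\qquad T_*=\sum_{l\ge0}T_l\le CT.$$
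Assume $\|x\|_\rho\le R$, and take $\delta$ so small that $T_*\le T_R$. For a Lipschitz function $\chi:H\to[0,1]$, define
$$\omega_j=\operatorname{osc}_{\delta_j}(P_{T_*-t_j}\chi),\qquad E_j=\{|L|_{t_j}\le1\}.$$

On $E_j$ we have $\|u_{t_j}\|_\rho\le C_R$, and $\rho\ge T_j$. So Lemma 9 applies at $u_{t_j}$ with parameter $\delta_j$ and constants independent of $j$. By the Markov property,
$$\mathbb E[1_{E_j}\omega_j(u_{t_j})]\le\mathbb E[1_{E_{j+1}}\omega_{j+1}(u_{t_{j+1}})]+\mathbb P(E_j\setminus E_{j+1})+CT_j.$$
By Lemma 5(b) and (2.1), uniformly on bounded sets,
$$\omega_j\le C\,\mathrm{Lip}(\chi)\,\delta_j+C(T_*-t_j)\longrightarrow0.$$
Summing over $j$ gives
$$\omega_0(x)\le\mathbb P(|L|_{T_*}>1)+CT_*\le CT.$$
The constant does not depend on $\chi$. The total variation distance is the supremum over Lipschitz test functions with values in $[0,1]$. Therefore
$$\|P_{T_*}(x,\cdot)-P_{T_*}(x',\cdot)\|_{TV}\le CT\qquad\text{if }\|x\|_\rho\le R,\ \|x-x'\|\le\delta.\tag{5.2}$$

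**General initial data.** Now assume only $\|x\|,\|x'\|\le R$, and put $\delta=C_R\|x-x'\|$. Run both solutions with the same noise for time $T=\rho$. By Lemma 5(b,c), with probability at least $1-CT$ we have $\|u_T\|_\rho\le C_R$ and $\|u_T-u_T'\|\le\delta$. By (5.2), the laws at time $T+T_*$ are within $CT$ in total variation.

This distance is nonincreasing in time, and $T+T_*\le t$ when $\delta$ is small. Larger distances $\|x-x'\|$ are covered by increasing $C$. This proves Theorem 4. ∎

## 6. Proof of Theorem 1

Take $\sigma=2$ and mean-zero functions for (NS). Take an integer $\sigma>d/2$ for (GL). In both cases $H$ embeds densely and compactly in $\mathcal X$.

The norms $\|\cdot\|_\rho$ are algebra norms up to a constant independent of $\rho$. Also $\mathcal Ku\cdot\nabla u=\operatorname{div}(u\,\mathcal Ku)$. So (F) holds, with the term $\nu u$ included in $F$.

The function $u-Qw$ solves a deterministic parabolic equation in which $w$ enters only through trigonometric polynomials with bounded coefficients. The classical energy estimates for (NS), the maximum principle for (GL), and parabolic smoothing give the following standard facts; see [KS, Chapter 2] and [He, Chapter 3].

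- **(W1)** Solutions are global and càdlàg in $\mathcal X$, and (G) holds.
- **(W2)** For $t>0$, the map $\Phi_t(\cdot,w):\mathcal X\to H$ is continuous, and $\|\Phi_t(x,w)\|\le C(t,\|x\|_{\mathcal X},|w|_t)$.
- **(W3)** If $x\in H$ and $w^n\to w$ boundedly and pointwise, then $\Phi_t(x,w^n)\to\Phi_t(x,w)$.

For (GL), the bound in (W2) is independent of $x$, as in [WXX]. Indeed, compare $\pm(u-Qw)$ with a positive solution of $\dot y=-cy^r+C(|w|_t)$. This bounds $\|u_{t/2}\|_\infty$ independently of $x$.

### 6.1 Verification of (H) and continuity

For (GL), $e_k$ is a fixed nonzero multiple of $B(e_{k-l},e_l,1,\dots,1)$. Taking $l$ among the signed coordinate vectors, we reach $e_k$ in $O(|k|)$ steps.

For (NS),
$$B(e_j,e_l)=\pm(j^\perp\cdot l)\big(|j|^{-2}-|l|^{-2}\big)e_{j+l}.$$
Under our assumption on $\mathcal Z$, repeated use of this formula reaches every nonzero frequency [HM1, §4]. In particular, each of the finitely many $e_k$ with $0<|k|<5$ is a fixed linear combination of trees.

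For $|k|\ge5$, choose a nonzero $l\in\{-1,0,1\}^2$ whose angle with $k$ lies in $(0,\pi/4]$. Then
$$9<|k-l|^2\le|k|^2-\sqrt2|k|+2\le(|k|-\tfrac12)^2.$$
The coefficient of $e_k$ in $B(e_{k-l},e_l)$ has modulus at least $\frac12-\frac19$. So $e_k$ is again reached in $O(|k|)$ steps.

In both cases, $e_k$ is a combination of trees with at most $C(1+|k|)$ leaves and with coefficient sum at most $C^{1+|k|}$. Taking real and imaginary parts gives (H) for every $\gamma\in(1,2)$.

If $x'\to x$ in $\mathcal X$, then Theorem 4, (W2) and dominated convergence give
$$\|P_{2t}(x,\cdot)-P_{2t}(x',\cdot)\|_{TV}\le\mathbb E\|P_t(\Phi_t(x,L),\cdot)-P_t(\Phi_t(x',L),\cdot)\|_{TV}\to0.$$

### 6.2 Full support

We use the saturation and scaling method of [AS, GHM]. Let $\mathcal T$ be the set of $g\in\mathcal X$ with the following property: for all $x\in\mathcal X$ and $\varepsilon>0$, there are $t\in(0,\varepsilon)$ and a step path $w$ with $w_0=0$ such that
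$$\|\Phi_t(x,w)-x-g\|_{\mathcal X}<\varepsilon.$$
The set $\mathcal T$ is closed. It is stable under addition, by concatenation of paths. It contains $\mathcal V_0=\operatorname{span}\{q_i\}$, by a single jump.

Define $\mathcal V_{j+1}=\mathcal V_j+\operatorname{span}B(\mathcal V_j,\dots,\mathcal V_j)$. Suppose $\mathcal V_j\subset\mathcal T$, and let $g\in\mathcal V_j$. For a smooth $\tilde x$ near $x$ and large $\lambda$, the function
$$\bar u_t=\tilde x+\lambda g+t\lambda^rF_r(g,\dots,g),\qquad0\le t\le\lambda^{-r},$$
solves the unforced equation up to an error $O(\lambda^{r-1})$ in $\mathcal X$. The $L^2$ energy estimate for (NS), or the maximum principle and $\sup f'<\infty$ for (GL), gives
$$\|\Phi_t(x+\lambda g,0)-\bar u_t\|_{\mathcal X}\le e^{C\lambda^{r-1}t}\big(\|x-\tilde x\|_{\mathcal X}+C\lambda^{r-1}t\big).$$
Letting $\lambda\to\infty$ and then $\tilde x\to x$, we get
$$\Phi_{\lambda^{-r}}(x+\lambda g,0)-\lambda g\to x+F_r(g,\dots,g).$$
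Since $\pm\lambda g\in\mathcal T$, it follows that $F_r(g,\dots,g)\in\mathcal T$.

For (GL), $r$ is odd. So these vectors are stable under real scalar multiplication, and polarization gives $\mathcal V_{j+1}\subset\mathcal T$.

For (NS), $\mathcal V_j$ is translation invariant, so it is spanned by sines and cosines. Each such mode $e$ satisfies $F_2(e,e)=0$. For two modes $e,e'$ and every real $s$, we therefore have $F_2(se+e',se+e')=sB(e,e')$. Again $\mathcal V_{j+1}\subset\mathcal T$.

By §6.1, $\mathcal T=\mathcal X$.

We can also reach a nonempty open set $U$ at a prescribed time $t$. First choose a control of duration less than $t/2$ that sends a neighborhood of zero into $U$. Then steer $x$ very close to zero in time less than $t/2$, wait, and apply that control. Waiting is possible because zero is an equilibrium of the unforced equation.

By (W2), we may assume $x\in H$. Let $w$ be a step path with $\Phi_t(x,w)\in U$. By (1.1), the clocks are almost surely strictly increasing. Spread each jump of $w$ over a short preceding interval in proportion to $dS^i$. This approximates $w$ boundedly and pointwise by paths $g^v$.

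By (W3), a uniform neighborhood of one such $g^v$ is mapped into $U$. Given $S$, this neighborhood has positive probability by the Cameron–Martin theorem. Hence $P_t(x,U)>0$.

### 6.3 Equivalence

Suppose $P_t(x,\Gamma)>0$, and let $0<s<\min(t,t')$. Then $P_s1_\Gamma$ is continuous and not identically zero. Full support gives $P_{t'}(x',\Gamma)>0$ for every $x'$. This completes the proof of Theorem 1. ∎

## 7. Mixing and large deviations

We use two published results.

- **Harris' theorem [HMS, Theorem 1.5].** Suppose $V\ge1$ and $P_tV\le Ce^{-ct}V+C$. Suppose that, for some $t_0$, every sublevel set $\mathcal B$ of $V$ satisfies $\sup_{x,x'\in\mathcal B}\|P_{t_0}(x,\cdot)-P_{t_0}(x',\cdot)\|_{TV}<1$. Then there is a unique invariant probability measure $\pi$, and $\|P_t(x,\cdot)-\pi\|_{TV}\le C'V(x)e^{-c't}$.

- **Wu's theorem [Wu, Theorem 2.1], as stated in [WXX, Theorem 3.1].** Consider a càdlàg, strong Feller, topologically irreducible Markov process on a Polish space, and a set $\mathcal I$ of initial laws. Let $\tau_K$ and $\tau_K^{(1)}$ be the first times in $K$ from time $0$ and from time $1$ onward. Suppose that for every $\lambda>0$ there is a compact set $K$ with
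$$\sup_{\mu\in\mathcal I}\mathbb E_\mu e^{\lambda\tau_K}<\infty,\qquad\sup_{x\in K}\mathbb E_xe^{\lambda\tau_K^{(1)}}<\infty.$$
Then the Donsker–Varadhan principle holds uniformly over $\mathcal I$.

### 7.1 Mixing

Let $\mathcal B$ be a bounded subset of $\mathcal X$ for (NS), or all of $\mathcal X$ for (GL). By (W2), the family $\{P_1(x,\cdot):x\in\mathcal B\}$ is tight.

By Theorem 1, there is a nonempty open set $U$ on which the laws $P_1(x,\cdot)$ are pairwise within $1/2$. The function $P_1(\cdot,U)$ is continuous and positive. By tightness, $P_2(\cdot,U)\ge c>0$ on $\mathcal B$. Hence
$$\sup_{x,x'\in\mathcal B}\|P_3(x,\cdot)-P_3(x',\cdot)\|_{TV}\le1-c^2/2.\tag{7.1}$$
For (GL), Harris' theorem with $V=1$ gives the mixing statement of Theorem 2.

For (NS), let $\mathfrak n$ be the Lévy measure of $L$. Recall that $\mathbb E|L_1|^p<\infty$ exactly when $\int_{|z|>1}|z|^p\,\mathfrak n(dz)<\infty$. Assume this, and apply Itô's formula to $V_p(u)=(1+\|u\|_{L^2}^2)^{p/2}$.

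- The nonlinearity conserves $\|u\|_{L^2}$, so the drift contributes at most $-p\nu V_p+p\nu V_{p-2}$.
- The Gaussian part and the jumps of size at most one contribute $O(V_{p-2})$.
- The large jumps contribute $o(V_p)$ as $\|u\|_{L^2}\to\infty$. Indeed, $|V_p(u+Qz)/V_p(u)-1|$ tends to zero for each $z$ and is at most $C(1+|z|^p)$.

The total is at most $-\frac{p\nu}2V_p+C$. After localization we obtain
$$P_tV_p\le e^{-p\nu t/2}V_p+C_p.\tag{7.2}$$
Harris' theorem and (7.1) prove Theorem 3(a).

### 7.2 The Donsker–Varadhan principle

Fix $\lambda>0$. We claim that there are a compact set $K$ and a function $V\ge1$ such that
$$\mathbb E_x[V(u_1)1_{\{u_1\notin K\}}]\le e^{-2\lambda}V(x)\qquad(x\in\mathcal X).\tag{7.3}$$

For (GL), take $V=1$ and use tightness.

For (NS) with all moments finite, take $V=V_p$ with $e^{-p\nu/2}\le\frac12e^{-2\lambda}$. Outside a bounded set, (7.3) follows from (7.2) for any $K$. On that bounded set, use the Cauchy–Schwarz inequality, (7.2) for $V_{2p}$, and tightness to choose $K$.

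Iterating (7.3) gives
$$\mathbb P_x(u_1,\dots,u_n\notin K)\le e^{-2\lambda n}V(x).$$
Both exponential moments in Wu's theorem are therefore bounded by $CV(x)$. Theorem 1 supplies the other hypotheses. This completes Theorem 2 and proves Theorem 3(b).

### 7.3 Necessity of all moments

We show that a single jump of size $R$ keeps the solution of (NS) large for a time proportional to $\log R$.

Fix $\lambda>\max_{k\in\mathcal Z}|k|^2$. With Fourier coefficients normalized in $L^2$, define
$$\Theta(u)=\sum_{k\ne0}\frac{\lambda-|k|^2}{|k|^2}|\hat u_k|^2.$$
This quadratic form is bounded on $L^2$, and $\Theta(Qz)\ge c|z|^2$. It is a linear combination of energy and enstrophy, so the nonlinearity conserves it. Along the unforced equation,
$$\frac d{dt}\Theta+2\nu\lambda\Theta=2\nu\sum_{k\neq0}\frac{(\lambda-|k|^2)^2}{|k|^2}|\hat u_k|^2\ge0.\tag{7.4}$$

Suppose the $p$-th moment of $L_1$ is infinite. Then
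$$\mathfrak n(R<|z|\le2R)\ge R^{-p-1}$$
along a sequence of dyadic $R\to\infty$. Define $T$ by $R=e^{4\nu\lambda T}$. Let $E_R$ be the event that $L$ has exactly one jump of size greater than one in $[0,T]$, that it occurs at a time $s_*\le1$, and that its size lies in $(R,2R]$. Then
$$\mathbb P(E_R)\ge R^{-p-1}e^{-T\mathfrak n(|z|>1)}=e^{-C_*T},$$
where $C_*$ does not depend on $R$.

Condition on $E_R$ and on this jump. The remaining noise $\tilde L$ is an independent square-integrable Lévy martingale. For a fixed initial point, the enstrophy estimate gives
$$\mathbb E\|u_{s_*-}\|_{L^2}^2\le C,\qquad\sup_{t\le T}\mathbb E\|u_t\|_{L^2}^2\le CR^2.$$
In particular, $\Theta(u_{s_*})\ge cR^2/2$ with conditional probability tending to one.

Apply Itô's formula. Its second-order terms are nonnegative because $\Theta(Qz)\ge0$. By (7.4), for $s_*\le t\le T$,
$$e^{2\nu\lambda t}\Theta(u_t)\ge e^{2\nu\lambda s_*}\Theta(u_{s_*})+\mathcal M_t,\qquad \mathcal M_t=2\int_{s_*}^te^{2\nu\lambda s}\,\Theta(u_{s-},Q\,d\tilde L_s).$$
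Here $\Theta(\cdot,\cdot)$ is the associated bilinear form. Doob's inequality gives
$$\mathbb E\sup_{t\le T}\mathcal M_t^2\le CR^2e^{4\nu\lambda T}=CR^3.$$
So, with conditional probability tending to one, $\Theta(u_t)\ge cR^{3/2}/4$ for all $t\in[1,T]$.

For $j\ge1$, let $\mathcal F_j$ be the set of probability measures $\mu$ with $\mu(\|u\|_{L^2}<j)\le1/2$. These sets are weakly closed and decreasing, and their intersection is empty. We have shown that
$$\limsup_{T\to\infty}\frac1T\log\mathbb P_x(\mathcal L_T\in\mathcal F_j)\ge-C_*\qquad\text{for every }j.$$
If the upper bound held with a good rate function $I$, the sets $\mathcal F_j\cap\{I\le C_*+1\}$ would be nonempty, compact and decreasing. Their intersection would be nonempty, a contradiction. This proves Theorem 3(c). ∎
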